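\documentclass[11pt]{amsart}
\usepackage{amsfonts, amsmath, amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\HH}{{\mathcal H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newtheorem{innertheorem}{Theorem}
\newenvironment{maintheorem}[1]
    {\renewcommand\theinnertheorem{#1}\innertheorem}
    {\endinnertheorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\title{Hypermetric Hilbert Geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which Hilbert geometries have a Crofton formula for distances with a positive measure on hyperplanes or, equivalently, embed isometrically in $L^1$. In every dimension this class contains all small smooth perturbations of an ellipsoid. Each $n$-dimensional member $K$, with its centroid at the origin, satisfies $-K \subset (1 + 2/n)K$, and the constant is sharp for every $n$. It follows that for $n \geq 3$ these geometries are Gromov hyperbolic, that $K$ is within Banach--Mazur distance $1 + O(\log n / n)$ of a ball, and that in infinite dimensions only hyperbolic geometry remains.
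\end{abstract}
\maketitle

\begin{flushright}
\begin{small}
\parbox{4in}{{\sl Here we only consider the case $n=2$ because the integral formulas developed in this section do not generalize to higher dimensional Hilbert geometries without very special assumptions about the body $K$.}} \\
--- R. Alexander, I. D. Berg, and R. L. Foote
\end{small}
\end{flushright}

\section{Introduction}

There are two classical ways to construct metrics whose geodesics are straight lines. Hilbert's takes the logarithm of a cross ratio in a convex domain. Busemann's takes a positive measure on the space of hyperplanes and lets the distance between two points be the measure of the hyperplanes that separate them. This paper solves the problem {\sl of deciding which Hilbert geometries can be obtained by Busemann's construction.}

In the plane all of them can~\cite{Alexander:1978, ABF}. In higher dimensions hyperbolic space can, by the classical Crofton formula. Alexander, Berg, and Foote~\cite[\S 3]{ABF} point out that other domains must be very special, and leave open which ones qualify. To our knowledge, ellipsoids have been the only known examples in dimension greater than two.

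By a {\sl convex domain} we mean a nonempty, bounded, open, convex set $K \subset \R^n$ with $n \geq 2$. For a unit vector $u$, let
$$
A_u(t) = {\rm vol}_{n-1} \{ x \in K : \langle u, x \rangle = t \}
$$
be the parallel section function, and let $I_u$ be the open interval on which it is positive. We write $|\partial|^n$ for the Fourier multiplier with symbol $|r|^n$ on the line. For even $n$ this is $(-1)^{n/2}$ times the $n$-th derivative. The metric notions in the following statement are recalled in Section~\ref{background}.

\begin{maintheorem}{I} \label{criterion}
For the Hilbert metric of a convex domain $K \subset \R^n$ the following conditions are equivalent:
\begin{enumerate}
\item it has a Crofton measure;
\item it embeds isometrically in $L^1$;
\item it is hypermetric;
\item it is of negative type;
\item for every unit vector $u$, the distribution $|\partial|^n A_u$ is nonnegative on $I_u$.
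\end{enumerate}
When they hold, a Crofton measure is given by $\frac18 (2\pi)^{2-n} \, |\partial|^n A_u(t) \, dt \, du$.
\end{maintheorem}

We call such domains {\sl hypermetric}. For $n = 2$, condition (5) says that the length of parallel chords is a concave function, and the planar theorem is recovered. The criterion also has a form that makes its projective invariance evident:

\begin{maintheorem}{I${}^\prime$} \label{Fourier-criterion}
Let $C \subset \R^{n+1}$ be the open cone over a convex domain $K$. Then $K$ is hypermetric if and only if the Fourier transform of the indicator function of $C \cup -C$ is nonnegative on the open set of nonzero linear forms whose kernel meets $C$.
\end{maintheorem}

A first consequence is that hyperbolic space is far from being the only example.

\begin{maintheorem}{II} \label{smooth}
In every dimension, a convex domain whose boundary is sufficiently $C^\infty$-close to a given ellipsoid is hypermetric.
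\end{maintheorem}

Nevertheless, hypermetric domains are special. A general convex domain with centroid at the origin satisfies $-K \subset nK$ and no more. Our main inequality replaces $n$ by a constant that tends to one.

\begin{maintheorem}{III} \label{centroid}
If $K \subset \R^n$ is hypermetric and its centroid is the origin, then
$$
-K \subset \Big(1 + \frac{2}{n}\Big) K .
$$
\end{maintheorem}

The constant is attained in every dimension, at the end of an explicit family of examples.

\begin{maintheorem}{IV} \label{power}
For $n \geq 3$ and $0 \leq \sigma < 1$, the convex domain
$$
K_\sigma = \{ (t,y) \in (-1,1) \times \R^{n-1} : |y|^2 < (1+t)^{1+\sigma} (1-t)^{1-\sigma} \}
$$
is hypermetric if and only if $\sigma \leq 1/(n-1)$. For $\sigma = 1/(n-1)$ its centroid divides its axis in the ratio $(n+2) : n$.
\end{maintheorem}

Theorem~\ref{centroid} applies to all bounded projective images of $K$ at once, and this makes it a strong restriction. It implies that {\it in dimension greater than two every hypermetric Hilbert geometry is Gromov hyperbolic} (Corollary~\ref{hyperbolic}). It also shows that the flexibility in Theorem~\ref{smooth} fades as the dimension grows.

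\begin{maintheorem}{V} \label{round}
There is an absolute constant $c$ with the following property. If $K \subset \R^n$ is hypermetric and its centroid is the origin, then some ellipsoid $E$ centered at the origin satisfies
$$
E \subset K \subset \Big(1 + \frac{c \log n}{n}\Big) E .
$$
\end{maintheorem}

In the limit, {\it an infinite-dimensional Hilbert geometry is of negative type only if all its finite-dimensional sections are hyperbolic spaces} (Corollary~\ref{infinite}).

The paper is organized in this way. Section~\ref{background} reviews earlier work and fixes notation. Theorems~\ref{criterion} and~\ref{Fourier-criterion} are proved in Section~\ref{distribution}. They rest on the remark that the Hilbert metric depends {\sl linearly} on the indicator function of the domain. Sections~\ref{smooth-section}, \ref{centroid-section}, and~\ref{power-section} contain the proofs of Theorems~\ref{smooth}, \ref{centroid}, and~\ref{power}. Theorem~\ref{round} and the two corollaries are derived in Section~\ref{applications}.

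\section{Background on Hilbert geometries and Crofton formulas} \label{background}

Let $x$ and $y$ be distinct points of a convex domain $K$, and let the line through them meet $\partial K$ at $p$ and $q$, in the order $p, x, y, q$. Their {\sl Hilbert distance} is
$$
d(x,y) = \frac12 \log \frac{|y-p| \, |x-q|}{|x-p| \, |y-q|} .
$$
It is invariant under projective transformations, and its restriction to an affine section of $K$ is the Hilbert distance of that section. It equals the length of the segment $xy$ for the continuous Finsler metric
$$
F(x,v) = \frac12 \Big( \frac{1}{t_+} + \frac{1}{t_-} \Big), \qquad x \pm t_\pm v \in \partial K, \quad t_\pm > 0 .
$$

\begin{definition}
A {\sl Crofton measure} for $d$ is a positive Borel measure on the hyperplanes meeting $K$ such that, for all $x, y \in K$, the hyperplanes meeting the segment $xy$ have measure $d(x,y)$.
\end{definition}

\begin{definition}
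A metric $d$ is {\sl hypermetric} if $\sum_{i,j} c_i c_j d(x_i,x_j) \leq 0$ for all finite families of points $x_i$ and integers $c_i$ with sum one. It is of {\sl negative type} if the same inequality holds for all real $c_i$ with sum zero.
\end{definition}

A Crofton measure gives an isometric embedding in $L^1$: send $x$ to the indicator function of the hyperplanes that separate it from a base point. Subsets of $L^1$ are hypermetric, and hypermetric spaces are of negative type~\cite[Ch.~6]{Deza-Laurent}. Thus the implications $(1) \Rightarrow (2) \Rightarrow (3) \Rightarrow (4)$ in Theorem~\ref{criterion} are standard.

Busemann's construction is described in~\cite{Busemann}. Pogorelov~\cite{Pogorelov} and Szab\'o~\cite{Szabo} showed that signed measures and distributions are needed to reach all projective metrics in dimension greater than two. Alexander~\cite{Alexander:1988} proved that positive measures correspond to hypermetric projective metrics. What is new in Theorem~\ref{criterion} is therefore condition (5) and the formula for the measure. For hyperbolic space, negative type goes back at least to Faraut and Harzallah~\cite{Faraut-Harzallah}.

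Crofton formulas for the Holmes--Thompson {\sl area of hypersurfaces}, which use measures on lines, behave differently. \'Alvarez Paiva and Fernandes~\cite{Alvarez-Fernandes} obtained them for smooth projective Finsler metrics, Schneider~\cite{Schneider:2006} constructed positive measures for polytopal Hilbert geometries, and Arya and Mount~\cite{Arya-Mount} recently gave a Cauchy formula for Funk geometries.

The link between negative type and positivity is the following classical result (see~\cite{BDCK}, \cite[Ch.~6]{Koldobsky}, and \cite[\S 3.5]{Schneider:book}).

\begin{theorem} \label{Levy}
A norm of negative type on $\R^n$ has the form $v \mapsto \int |\langle u,v \rangle| \, d\nu(u)$ for some positive even measure $\nu$ on the unit sphere. No other even signed measure represents it in this way.
\end{theorem}

Deciding this kind of positivity by Fourier transforms and derivatives of parallel section functions is the method of Koldobsky~\cite{Koldobsky} and of Gardner, Koldobsky, and Schlumprecht~\cite{GKS}. They use the derivatives at the center of a symmetric body, whereas we need them at every hyperplane that meets the domain.

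Finally, we recall the characteristic function of a cone~\cite{Vinberg}. Let $C = \{ (rx, r) : x \in K, \ r > 0 \}$, and let $C^*$ be the open cone of linear forms that are positive on $\overline{C} \setminus \{0\}$. The function
$$
\varphi(\xi) = \int_C e^{-\xi(z)} \, dz , \qquad \xi \in C^* ,
$$
is smooth, is homogeneous of degree $-(n+1)$, and tends to infinity at $\partial C^*$. Each slice $K^\xi = C \cap \{ \xi = 1 \}$ is a bounded projective image of $K$. If $z_\xi$ is its centroid, integration along rays gives
\begin{equation} \label{gradient}
d_\xi (\log \varphi)(\alpha) = -(n+1) \, \alpha(z_\xi) .
\end{equation}

When $K$ is the unit ball, Lorentz invariance and homogeneity determine $\varphi$ up to a constant $\gamma_n > 0$. Analytic continuation then yields
\begin{equation} \label{Lorentz}
\int_{|x| < r} e^{-\zeta r + i \langle u,x \rangle} \, dx \, dr = \gamma_n \, (\zeta^2 + |u|^2)^{-(n+1)/2}
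\end{equation}
for ${\rm Re}\, \zeta > 0$ and $u \in \R^n$. Complex powers are principal unless otherwise stated, and our Fourier transform is $\widehat{f}(\xi) = \int f(x) e^{i \langle \xi, x \rangle} dx$.

\section{The Crofton distribution} \label{distribution}

For a nonzero vector $u$, define a tempered distribution $D_u$ on the line by
$$
\langle D_u, \chi \rangle = \int_K (|\partial|^n \chi)(\langle u, x \rangle) \, dx .
$$
It depends continuously on $u$, and for unit vectors it equals $|\partial|^n A_u$.

Let $\omega_\epsilon \geq 0$ be a smooth radial approximate identity on $\R^n$, supported in the ball of radius $\epsilon$. We write $D_u^\epsilon$ for the convolution of $D_u$ with the one-dimensional marginal of $\omega_\epsilon$. At points $x \in K$ whose distance to $\partial K$ exceeds $\epsilon$, we set
$$
F_\epsilon(x,v) = \int F(x-z,v) \, \omega_\epsilon(z) \, dz .
$$

\begin{lemma} \label{inversion}
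With $c_n = \frac18 (2\pi)^{2-n}$, we have
$$
F_\epsilon(x,v) = c_n \int_{S^{n-1}} |\langle u,v \rangle| \, D_u^\epsilon(\langle u,x \rangle) \, du .
$$
\end{lemma}

\begin{proof}
For $x \in K$ the definition of $F$ can be written as
$$
2F(x,v) = \int_\R \big( 1_K(x) - 1_K(x+sv) \big) \frac{ds}{s^2} .
$$
The same identity therefore holds with $F_\epsilon$ in place of $F$ and with $f = 1_K * \omega_\epsilon$ in place of $1_K$. Symmetrize the integrand in $s$, apply Fourier inversion to $f \in C_c^\infty(\R^n)$, and use $\int_\R (1 - \cos \lambda s) s^{-2} ds = \pi |\lambda|$. This gives
\begin{align*}
F_\epsilon(x,v) &= \frac{\pi}{2 (2\pi)^n} \int_{\R^n} |\langle k,v \rangle| \, \widehat{f}(k) e^{-i \langle k,x \rangle} \, dk \\
&= \frac{\pi}{4 (2\pi)^n} \int_{S^{n-1}} |\langle u,v \rangle| \int_\R |r|^n \widehat{f}(ru) e^{-ir \langle u,x \rangle} \, dr \, du .
\end{align*}
Since $\widehat{f}(ru) = \widehat{A_u}(r) \, \widehat{\omega_\epsilon}(ru)$, the inner integral is $2\pi D_u^\epsilon(\langle u,x \rangle)$.
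\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
Only $(4) \Rightarrow (5)$ and $(5) \Rightarrow (1)$ remain to be shown.

Assume (4). As $s \to 0^+$, the quotient $d(x+sv, x+sw)/s$ tends to $F(x,v-w)$. Hence every norm $F(x,\cdot)$ is of negative type, and so is the average $F_\epsilon(x,\cdot)$. The function $u \mapsto D_u^\epsilon(\langle u,x \rangle)$ is even and continuous, so Lemma~\ref{inversion} and Theorem~\ref{Levy} show that it is nonnegative. Thus $D_u^\epsilon \geq 0$ on any given compact subset of $I_u$ once $\epsilon$ is small. Letting $\epsilon \to 0$ gives (5).

Assume (5). Then $\mu = c_n D_u(t) \, dt \, du$ is a nonnegative distribution, and hence a Radon measure, on the set of pairs $(u,t)$ with $u \in S^{n-1}$ and $t \in I_u$. We view it as a measure on the hyperplanes $\langle u, \cdot \rangle = t$, and write $\mu[x,y]$ for the measure of those that meet the segment $xy$. Integrating Lemma~\ref{inversion} along this segment gives
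$$
\int d(x-z,y-z) \, \omega_\epsilon(z) \, dz = \int \mu[x-z,y-z] \, \omega_\epsilon(z) \, dz .
$$
Consequently, for each vector $w$, we have $d(x,x+w) = \mu[x,x+w]$ for almost all $x \in K \cap (K-w)$.

Any point $p \in K$ therefore lies inside arbitrarily small simplices on all of whose edges $d$ and $\mu$ agree. A hyperplane through $p$ meets one of these edges, so the hyperplanes through $p$ form a null set. By dominated convergence $\mu[x,y]$ is continuous in $(x,y)$, and it equals $d(x,y)$ everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Fourier-criterion}]
Let $m$ be the Fourier transform of the indicator function of $C \cup -C$, and let $\HH$ be the set of nonzero forms whose kernel meets $C$. Write forms as $\xi = (u,-t)$. Then $\xi \in \HH$ exactly when $u \neq 0$ and the hyperplane $\langle u, \cdot \rangle = t$ meets $K$. For a test function $\chi(u,t)$ on $\HH$,
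$$
\langle m, \chi \rangle = \int_K \int_\R |r|^n \iint \chi(u,t) e^{ir(\langle u,x \rangle - t)} \, dt \, du \, dr \, dx = 2\pi \int \langle D_u, \chi(u,\cdot) \rangle \, du .
$$
Since $D_u$ is continuous in $u$, and rescaling $u$ only rescales $D_u$, the inequality $m \geq 0$ on $\HH$ is equivalent to condition (5).
\end{proof}

We keep the notation $m$ and $\HH$ from now on. For any $\ell \in C^*$ we have
\begin{equation} \label{boundary-value}
m(\xi) = \lim_{\epsilon \to 0^+} 2 \, {\rm Re} \int_C e^{-\epsilon \ell(z) + i \xi(z)} \, dz
\end{equation}
in the sense of distributions. In particular, \eqref{Lorentz} shows that for the unit ball and $|u| = 1$,
\begin{equation} \label{ball}
D_u(t) = \frac{\gamma_n}{\pi} (1-t^2)^{-(n+1)/2} , \qquad |t| < 1 .
\end{equation}
This is the invariant measure on the hyperplanes of hyperbolic space.

\section{Smooth domains near an ellipsoid} \label{smooth-section}

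The space of hyperplanes meeting a domain is not compact, so the positivity of \eqref{ball} does not by itself survive perturbation. We need estimates that are uniform up to the tangent hyperplanes.

\begin{lemma} \label{weighted}
For $g \in C^{n+1}[-1,1]$ and $|t| < 1$,
$$
\Big| \, |\partial|^n \big[ (1-t^2)_+^{(n-1)/2} g \big] (t) \Big| \leq M_n \| g \|_{C^{n+1}} (1-t^2)^{-(n+1)/2} ,
$$
where $M_n$ depends only on $n$.
\end{lemma}

\begin{proof}
For even $n$ this follows from the Leibniz rule. For $n = 2k+1$ the operator $|\partial|^n$ is, up to sign, the $n$-th derivative followed by the Hilbert transform. The function $(1-t^2)^k g$ vanishes to order $k$ at $\pm 1$. Hence the $n$-th derivative of its extension by zero is the sum of a function that is $C^1$ on $[-1,1]$ and of derivatives of order at most $k$ of Dirac masses at $\pm 1$. Their Hilbert transforms are $O(1 + |\log(1-t^2)|)$ and $O((1-t^2)^{-k-1})$ respectively, with constants controlled by $\| g \|_{C^{n+1}}$.
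\end{proof}

\begin{lemma} \label{sections}
Identify $I_u$ with $(-1,1)$ by an increasing affine map, and write $A_u(t) = (1-t^2)^{(n-1)/2} g_u(t)$. If $\partial K$ tends to the unit sphere in the $C^\infty$ topology, then $g_u$ tends to a positive constant in $C^\infty[-1,1]$, uniformly in $u$.
\end{lemma}

\begin{proof}
Rotating the domains does not affect their convergence, so we may fix $u$. On compact subintervals of $(-1,1)$ the claim follows from transversality. It remains to treat an endpoint, say $t = 1$.

After a small translation, the boundary near that end is a graph $t = 1 - f(y)$. Here $f$ has a nondegenerate minimum $f(0) = 0$ and tends smoothly to $1 - \sqrt{1-|y|^2}$ near the origin. For $\theta \in S^{n-2}$, the map $r \mapsto r \sqrt{f(r\theta)/r^2}$ is a diffeomorphism near $0$. Its inverse has the form $s \mapsto s R(\theta,s)$, where $R$ is smooth and $R(-\theta,-s) = R(\theta,s)$. For small $s > 0$, the section at $t = 1-s^2$ has volume $s^{n-1} G(s)$, with
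$$
G(s) = \frac{1}{n-1} \int_{S^{n-2}} R(\theta,s)^{n-1} \, d\theta .
$$
This is an even smooth function that depends continuously on $f$. On even functions the operator $d/d(s^2)$ is given by $G \mapsto \frac12 \int_0^1 G''(\tau s) \, d\tau$, and so it is continuous in the $C^\infty$ topology. Therefore $G$ is a smooth function of $t$, and it converges smoothly to the corresponding function for the ball.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{smooth}]
By affine invariance we may assume that the ellipsoid is the unit ball. In the normalization of Lemma~\ref{sections}, the two lemmas and \eqref{ball} show that $(1-t^2)^{(n+1)/2} |\partial|^n A_u(t)$ tends to a positive constant as $K$ tends to the ball. The convergence is uniform in $u$ and in $t \in (-1,1)$. Hence condition (5) of Theorem~\ref{criterion} holds for all nearby domains.
\end{proof}

\section{The centroid inequality} \label{centroid-section}

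We test condition (5) against the two nonnegative functions
$$
\psi_\kappa(t) = (1-t^2)_+^{n/2} (1 + \kappa t) , \qquad \kappa = \pm 1 .
$$
The next lemma is a higher-order form of identities of Getoor~\cite{Getoor} and Dyda~\cite{Dyda} for the fractional Laplacian.

\begin{lemma} \label{test}
On $(-1,1)$ we have $|\partial|^n \psi_\kappa = n! \, \big( 1 + \kappa (n+1) t \big)$.
\end{lemma}

\begin{proof}
For even $n$, differentiate the polynomial $(t^2-1)^{n/2}(1+\kappa t)$, whose two leading terms are $\kappa t^{n+1} + t^n$.

For odd $n$ we have $|\partial|^n = (-1)^{(n-1)/2} \partial^n H$, where
$$
Hf(t) = \frac1\pi \, {\rm p.v.} \! \int \frac{f(s)}{t-s} \, ds .
$$
Take the branch of $(z^2-1)^{n/2}(1+\kappa z)$ on the complement of $[-1,1]$ whose polynomial part at infinity is $P(z) = \kappa z^{n+1} + z^n + \cdots$. Its boundary values from above and below are $\pm i^n \psi_\kappa$. By Cauchy's formula,
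$$
(z^2-1)^{n/2}(1+\kappa z) - P(z) = \frac{i^{n-1}}{\pi} \int_{-1}^1 \frac{\psi_\kappa(s)}{s-z} \, ds .
$$
Averaging the two boundary values gives $P = (-1)^{(n-1)/2} H \psi_\kappa$ on $(-1,1)$. Thus $|\partial|^n \psi_\kappa = P^{(n)}$ there.
\end{proof}

The functions $\psi_\kappa$ do not have compact support in $(-1,1)$, and for some directions $u$ boundary terms do appear. The following lemma shows that such directions are exceptional.

\begin{lemma} \label{decay}
For any convex domain and almost every $u$, there is a constant $M$ such that $A_u(t) \leq M \, {\rm dist}(t, \partial I_u)^{(n-1)/2}$.
\end{lemma}

\begin{proof}
By Alexandrov's theorem, for almost every $u$ the support function $h$ of $K$ has a second-order Taylor expansion at both $u$ and $-u$. Put $p = \nabla h(u)$. Since $h$ is Lipschitz, there is $B > 0$ such that
$$
h(u+w) \leq \langle p, u+w \rangle + B|w|^2 \quad \text{for all } w \in \R^n .
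$$
If $x \in K$ and $\langle u,x \rangle = h(u) - s$, it follows that $\langle x-p, w \rangle \leq s + B|w|^2$. Taking $w = (x-p)/(2B)$ gives $|x-p|^2 \leq 4Bs$. The section at depth $s$ thus lies in a ball of radius $2\sqrt{Bs}$. The other end of $I_u$ is treated in the same way.
\end{proof}

\begin{maintheorem}{III}
If $K \subset \R^n$ is hypermetric and its centroid is the origin, then $-K \subset (1 + 2/n) K$.
\end{maintheorem}

\begin{proof}
Fix $u$ as in Lemma~\ref{decay}, identify $I_u$ with $(-1,1)$, and write $A = A_u$. For small $\epsilon > 0$ put $\lambda = 1 - 2\epsilon$. Let $\psi^\epsilon$ be the convolution of $\psi_\kappa(\cdot/\lambda)$ with $\epsilon^{-1} \omega(\cdot/\epsilon)$, where $\omega$ is a smooth even probability density supported in $[-1,1]$. Then $\psi^\epsilon$ is a nonnegative test function on $(-1,1)$, and Theorem~\ref{criterion} gives
\begin{equation} \label{tested}
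\int_{-1}^1 A \, |\partial|^n \psi^\epsilon \, dt \geq 0 .
\end{equation}

For $|t| < 1 - 3\epsilon$, Lemma~\ref{test} shows that
$$
|\partial|^n \psi^\epsilon(t) = \lambda^{-n} n! \, \big( 1 + \kappa (n+1) t/\lambda \big) .
$$
For the remaining values of $t$ we use the standard decay of Bessel functions, which gives $\widehat{\psi_\kappa}(r) = O(|r|^{-n/2-1})$. It implies
$$
\big\| \, |\partial|^n \psi^\epsilon \big\|_\infty = O \Big( \int_\R |r|^{n/2-1} |\widehat{\omega}(\epsilon r)| \, dr \Big) = O(\epsilon^{-n/2}) .
$$
By Lemma~\ref{decay}, the set $1 - 3\epsilon \leq |t| < 1$ contributes $O(\epsilon \cdot \epsilon^{(n-1)/2} \cdot \epsilon^{-n/2}) = O(\epsilon^{1/2})$ to \eqref{tested}. In the limit,
$$
\int_{-1}^1 A(t) \big( 1 \pm (n+1) t \big) \, dt \geq 0 .
$$

The coordinate $t_0$ of the centroid therefore satisfies $|t_0| \leq 1/(n+1)$. In terms of the support function,
$$
\frac{h(-u)}{h(u)} = \frac{1+t_0}{1-t_0} \leq \frac{n+2}{n} .
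$$
This holds for almost every $u$, and by continuity for all $u$.
\end{proof}

Applying the theorem to all the slices $K^\xi$ gives its projective form.

\begin{corollary} \label{projective}
Let $K$ be hypermetric. If $\alpha, \beta \in \partial C^*$ and $\xi = \alpha + \beta \in C^*$, then
$$
|\alpha(z_\xi) - \beta(z_\xi)| \leq \frac{1}{n+1} .
$$
\end{corollary}

\begin{proof}
The slice $K^\xi$ is hypermetric. On it the forms $\alpha$ and $\beta$ have sum one, and each has infimum zero. Hence $\alpha - \beta$ maps $K^\xi$ onto $(-1,1)$, and Theorem~\ref{centroid} bounds its value at the centroid.
\end{proof}

\section{Power cones} \label{power-section}

Put $N = n-1$, $a = (1+\sigma)/2$, and $b = (1-\sigma)/2$. In suitable linear coordinates the cone over $K_\sigma$ is the {\sl power cone}
$$
C_N = \{ (x_0,x_1,y) \in (0,\infty)^2 \times \R^N : |y| < x_0^a x_1^b \} .
$$
Since $K_0$ is a ball, we assume $0 < \sigma < 1$. We allow any $N \geq 1$, and write $m_N(\xi_0,\xi_1,\eta)$ for the Fourier transform of the indicator function of $C_N \cup -C_N$.

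Let $\tau_0 = a^{-a} b^{-b}$. By the weighted inequality of arithmetic and geometric means, $\HH$ is the union of the three sets
\begin{align*}
\HH_- &= \{ \xi_0 \xi_1 < 0 \} , \\
\HH_+ &= \{ \xi_0 \xi_1 > 0 , \ |\eta| > \tau_0 |\xi_0|^a |\xi_1|^b \} , \\
\HH_0 &= \{ \xi_0 \xi_1 = 0 , \ \eta \neq 0 \} .
\end{align*}
They correspond to the hyperplanes that cross the axis of $K_\sigma$, those that miss its closure, and those that pass through one of its ends. Only the first set will impose a restriction on $\sigma$.

For ${\rm Re}\, \zeta_0 > 0$ and ${\rm Re}\, \zeta_1 > 0$, set
$$
\Phi_N(\zeta_0,\zeta_1,\eta) = \int_{C_N} e^{-\zeta_0 x_0 - \zeta_1 x_1 + i \langle \eta, y \rangle} \, dx_0 \, dx_1 \, dy .
$$
By \eqref{boundary-value}, $m_N$ is the limit of $2 \, {\rm Re}\, \Phi_N(\epsilon - i\xi_0, \epsilon - i\xi_1, \eta)$ as $\epsilon \to 0^+$.

\subsection{Hyperplanes that cross the axis}

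We shall express $\Phi_N$ as an average of the functions that belong to round cones.

\begin{lemma} \label{factor}
Let $X_0$ and $X_1$ be independent standard exponential random variables. There is a bounded random variable $\Lambda > 0$, independent of them, such that $X_0^a X_1^b$ and $\Lambda \sqrt{X_0 X_1}$ have the same law.
\end{lemma}

\begin{proof}
It suffices to find $\Lambda$ such that, for all real $w \geq 0$,
$$
\E \Lambda^w = R(w) := \frac{\Gamma(1+aw) \, \Gamma(1+bw)}{\Gamma(1+w/2)^2} .
$$
Put $k_c(t) = (e^{t/c}-1)^{-1}$. Malmst\'en's formula reads
$$
\log \Gamma(1+cw) = \Gamma'(1) \, cw + \int_0^\infty (e^{-wt} - 1 + wt) \, k_c(t) \frac{dt}{t} .
$$
Since $a + b = 1$, it gives
$$
\log R(w) = \int_0^\infty (e^{-wt} - 1 + wt) \, \big( k_a + k_b - 2k_{1/2} \big)(t) \frac{dt}{t} .
$$
The derivative $\partial_c k_c(t) = t / (2c \sinh \frac{t}{2c})^2$ increases with $c$. Thus $k_c$ is convex in $c$, and $k_a + k_b - 2k_{1/2} \geq 0$. By the L\'evy--Khintchine theorem, $R(w) = \E e^{wY}$ for some real random variable $Y$. Take $\Lambda = e^Y$. It is bounded because $R(w)^{1/w}$ tends to $2a^a b^b$, by Stirling's formula.
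\end{proof}

\begin{proposition} \label{crossing}
If $N \geq 2$ and $\sigma \leq 1/N$, then $m_N \geq 0$ on $\HH_-$.
\end{proposition}

\begin{proof}
Let $g(\rho) = \int_{|y| < \rho} e^{i \langle \eta,y \rangle} dy$ and $Z = \zeta_0^a \zeta_1^b$. For positive real $\zeta_0$ and $\zeta_1$, Lemma~\ref{factor} gives
$$
\zeta_0 \zeta_1 \Phi_N = \E \, g\big( X_0^a X_1^b / Z \big) = \E \, g\big( \Lambda \sqrt{X_0 X_1} / Z \big) .
$$
For a fixed value of $\Lambda$, the last expectation is an integral over the round cone $|y|^2 < x_0 x_1$, and \eqref{Lorentz} evaluates it. With $W = 2Z/\Lambda$ we obtain
\begin{equation} \label{mixture}
\Phi_N = \frac{\gamma_n}{2 \zeta_0 \zeta_1} \, \E \left[ \frac{W^2}{(W^2 + |\eta|^2)^{(N+2)/2}} \right] .
\end{equation}

Because $\Lambda$ is bounded, the expression in brackets is uniformly bounded when $Z$ stays in a compact subset of the half-plane ${\rm Re}\, Z > 0$. So \eqref{mixture} extends analytically to all $\zeta_0$, $\zeta_1$ with positive real part.

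Now let $\zeta_j = \epsilon - i\xi_j$ with $\xi_0 \xi_1 < 0$. As $\epsilon \to 0$, the product $\zeta_0 \zeta_1$ tends to $|\xi_0 \xi_1|$, and $\arg W$ tends to $\pm \theta$, where $\theta = \pi\sigma/2$. The convergence in \eqref{mixture} is thus locally uniform on $\HH_-$. Up to complex conjugation, we may assume that $\arg W = \theta$ in the limit. Then $W^2 + |\eta|^2$ has argument in $[0, 2\theta]$, and the expression in brackets has argument in $[-N\theta, 2\theta]$. Our hypotheses say that this interval lies in $[-\pi/2, \pi/2]$. Hence the real part of the limit is nonnegative.
\end{proof}

\subsection{Hyperplanes that miss the axis}

\begin{proposition} \label{missing}
For all $N \geq 1$ and $0 < \sigma < 1$, we have $m_N \geq 0$ on $\HH_+$.
\end{proposition}

\begin{proof}
As $m_N$ is even, we may assume that $\xi_0, \xi_1 > 0$. We first take $N = 1$ and $\eta > 0$, and then raise the dimension.

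Parametrize the two quadrants $x_0 x_1 > 0$ by $(x_0,x_1) = r(e^{bv}, e^{-av})$, with $r \neq 0$ and $v \in \R$. The area element is $|r| e^{-\sigma v} dr \, dv$, and the double cone is given by $|y| < |r|$. Put $\tau(v) = \xi_0 e^{bv} + \xi_1 e^{-av}$. Integrating first in $y$ and then in $r$, we get, as distributions,
$$
m_1 = \frac{2}{\eta} \iint r \sin(\eta r) \, e^{ir\tau(v)} e^{-\sigma v} \, dr \, dv = -\frac{2\pi}{\eta} \, \frac{\partial^2}{\partial \eta^2} \int_{\tau(v) < \eta} e^{-\sigma v} \, dv .
$$
A translation in $v$ shows that the last integral is $(\xi_0/\xi_1)^\sigma \, V(\eta \, \xi_0^{-a} \xi_1^{-b})$. Here, for $s > \tau_0$,
$$
V(s) = \frac{e^{-\sigma v_-} - e^{-\sigma v_+}}{\sigma} ,
$$
and $v_- < v_+$ are the two solutions of $e^{bv} + e^{-av} = s$.

Both $z = e^{v_-}$ and $z = e^{-v_+}$ satisfy an equation of the form $z = s^{-p}(1+z)^p$, with $p = 1/a$ and $p = 1/b$ respectively. For large $s$, Lagrange inversion gives
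$$
z^q = \sum_{k \geq 0} \frac{q}{k+q} \binom{p(k+q)}{k} s^{-p(k+q)} , \qquad q = \pm\sigma .
$$
Therefore
\begin{align*}
V(s) = \frac{s^{\sigma/a}}{\sigma} &- \sum_{k \geq 1} \frac{1}{k-\sigma} \binom{(k-\sigma)/a}{k} s^{-(k-\sigma)/a} \\
&- \sum_{k \geq 0} \frac{1}{k+\sigma} \binom{(k+\sigma)/b}{k} s^{-(k+\sigma)/b} .
\end{align*}
The $k$-th roots of the binomial coefficients tend to $p^p/(p-1)^{p-1} = \tau_0^p$. Both series thus converge for $s > \tau_0$, and by analyticity they represent $V$ on that whole interval.

Each binomial coefficient is positive, since its upper entry exceeds $k-1$. Moreover $0 < \sigma/a < 1$. It follows that $-V''(s)/s$, and with it $m_1$, is {\sl a series of negative powers of $\eta$ with positive coefficients.}

Now regard $\Phi_N$ as a function of $s = |\eta| > 0$. The usual recursion for Fourier transforms of radial functions gives $\Phi_{N+2} = -2\pi s^{-1} \partial_s \Phi_N$. The same relation then holds between the distributions $m_{N+2}$ and $m_N$. The operator $-s^{-1}\partial_s$ preserves series of the kind just found, which proves the proposition for odd $N$.

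For even $N$, let $\chi \geq 0$ be a test function on $\HH_+$. The Schwartz function $\chi \cdot e^{-\epsilon \eta_{N+1}^2}$ is nonnegative and is supported in the set $\HH_+$ of the next dimension. Its pairing with $m_{N+1}$ is therefore nonnegative. This pairing is the integral of $\widehat{\chi}(x_0,x_1,y) \, G_\epsilon(y_{N+1})$ over $C_{N+1} \cup -C_{N+1}$, where $G_\epsilon$ is a Gaussian of mass $2\pi$ that concentrates at $0$. By dominated convergence it tends to $2\pi \langle m_N, \chi \rangle$ as $\epsilon \to 0$.
\end{proof}

\subsection{Hyperplanes through the ends of the axis}

\begin{lemma} \label{removable}
If $m_N \geq 0$ on $\HH_- \cup \HH_+$, then $m_N \geq 0$ on $\HH$.
\end{lemma}

\begin{proof}
Positivity is a local property, and mollifiers can be chosen to be products. So it suffices to test $m_N$ against products $\chi_0(\xi_0) \chi_1(\xi_1) \chi_2(\eta)$ of nonnegative functions supported near a point of $\HH_0$. In particular we may assume that $\chi_2(0) = 0$. The pairing equals
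\begin{equation} \label{pairing}
2 \, {\rm Re} \int_0^\infty \!\! \int_0^\infty \widehat{\chi_0}(x_0) \, \widehat{\chi_1}(x_1) \, G(x_0^a x_1^b) \, dx_0 \, dx_1 ,
\end{equation}
where $G(\rho) = \int_{|y| < \rho} \widehat{\chi_2}(y) \, dy$. The function $G$ is bounded, and it tends to $(2\pi)^N \chi_2(0) = 0$ at infinity.

Choose a cutoff $0 \leq \beta \leq 1$ that equals one near $0$, and replace $\chi_0$ by $\chi_0 \, \beta(\cdot/\epsilon)$. The Fourier transform of this function is $\epsilon \widehat{f_\epsilon}(\epsilon x_0)$, where $f_\epsilon = \chi_0(\epsilon \, \cdot) \beta$. The functions $\widehat{f_\epsilon}(x)$ are $O((1+x^2)^{-1})$ uniformly in $\epsilon$. After rescaling $x_0$, the integral in \eqref{pairing} becomes
$$
\iint \widehat{f_\epsilon}(x_0) \, \widehat{\chi_1}(x_1) \, G(\epsilon^{-a} x_0^a x_1^b) \, dx_0 \, dx_1 ,
$$
which tends to zero by dominated convergence.

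Up to an arbitrarily small error we may thus assume that $\chi_0$ vanishes near $0$, and then likewise that $\chi_1$ does. The product is now supported in $\HH_- \cup \HH_+$, where its pairing with $m_N$ is nonnegative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{power}]
If $\sigma \leq 1/(n-1)$, then Propositions~\ref{crossing} and~\ref{missing} and Lemma~\ref{removable} show that $m_N \geq 0$ on $\HH$. By Theorem~\ref{Fourier-criterion}, $K_\sigma$ is hypermetric.

The sections of $K_\sigma$ orthogonal to its axis have volume proportional to $(1+t)^{aN}(1-t)^{bN}$. Its centroid is therefore at
$$
t = \frac{\sigma N}{N+2} = \frac{\sigma (n-1)}{n+1} .
$$
This equals $1/(n+1)$ when $\sigma = 1/(n-1)$. For larger $\sigma$ it exceeds $1/(n+1)$, and Theorem~\ref{centroid} shows that $K_\sigma$ is not hypermetric.
\end{proof}

\section{Rigidity theorems and applications} \label{applications}

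Our first application needs two facts about the space of properly convex open subsets of real projective $n$-space, with the Hausdorff topology.

\begin{theorem}[Benz\'ecri~\cite{Benzecri}, Benoist~\cite{Benoist}] \label{BB}
Let $\mathcal{F}$ be a closed, projectively invariant family of properly convex open sets.
\begin{enumerate}
\item If no member of $\mathcal{F}$ has a triangle as a two-dimensional section, then all members are strictly convex and have $C^1$ boundary.
\item If all members of $\mathcal{F}$ are strictly convex, then there is a $\delta$ such that all their Hilbert geometries are $\delta$-hyperbolic.
\end{enumerate}
\end{theorem}

\begin{corollary} \label{hyperbolic}
A hypermetric domain of dimension $n \geq 3$ is strictly convex and has $C^1$ boundary. Its Hilbert geometry is $\delta$-hyperbolic for an absolute constant $\delta$.
\end{corollary}

\begin{proof}
Hilbert distances depend continuously on the domain. Hence the hypermetric domains form a closed invariant family, and so do their duals.

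Suppose that the dual of a hypermetric domain has a triangular section. Then there are forms $\alpha_0, \alpha_1, \alpha_2 \in \partial C^*$ whose sum $\xi$ lies in $C^*$, while the sum of any two of them lies in $\partial C^*$. Corollary~\ref{projective}, applied to $\alpha_i$ and $\xi - \alpha_i$, gives $\alpha_i(z_\xi) \geq n/(2n+2)$. Adding the three inequalities yields $1 \geq 3n/(2n+2)$, that is, $n \leq 2$.

By Theorem~\ref{BB}, for $n \geq 3$ the duals are strictly convex and $C^1$. The same then holds for the domains themselves, which are therefore uniformly hyperbolic in each dimension. Finally, every geodesic triangle has straight sides and lies in a three-dimensional section, which is again hypermetric. The constant for $n = 3$ thus serves for all $n$.
\end{proof}

We turn to Theorem~\ref{round}. Place the centroid of the hypermetric domain $K$ at the origin, and write $\| x \|$ for the value at $x$ of its support function. The polar domain is $\Omega = \{ \| x \| < 1 \}$, and Theorem~\ref{centroid} says that $\| {-x} \| \leq (1+2/n) \| x \|$. In the rest of this section all implied constants are absolute.

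\begin{lemma} \label{parallelogram}
If $\| x \| \leq 1$ and $\| y \| \leq 1$, then
$$
\| y+x \|^2 + \| y-x \|^2 = 2\| x \|^2 + 2\| y \|^2 + O(1/n) .
$$
\end{lemma}

\begin{proof}
Identify $x \in \Omega$ with the form $(-x,1) \in C^*$. Let $P$ be the restriction to $\Omega$ of $\varphi^{-2/(n+1)}$, normalized so that $P(0) = 1$. On a chord of $\Omega$ with endpoints $\alpha$ and $\beta$, homogeneity shows that $P(s\alpha + (1-s)\beta)$ is a constant multiple of
$$
s(1-s) \, \varphi(e^w \alpha + e^{-w} \beta)^{-2/(n+1)} , \qquad w = \frac12 \log \frac{s}{1-s} .
$$
Here $w$ is arclength for the Hilbert metric of $\Omega$. By \eqref{gradient} and Corollary~\ref{projective}, the derivative of $\log \varphi(e^w \alpha + e^{-w} \beta)$ with respect to $w$ lies in $[-1,1]$. In other words, {\sl if $q$ is a quadratic polynomial that is positive on a chord and vanishes at its ends, then $\log(P/q)$ is $2/(n+1)$-Lipschitz along that chord.}

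The set $B = \{ \| x \| \leq 1/2 \}$ lies within Hilbert distance $\log 2$ of the origin. Using the chord through $0$ and $x \in B$, we find
$$
P(x) = (1 - \| x \|)(1 + \| {-x} \|)\big(1 + O(1/n)\big) = 1 - \| x \|^2 + O(1/n) .
$$
Using an arbitrary chord, we then see that on every segment in $B$ the function $\| \cdot \|^2$ is within $O(1/n)$ of a polynomial of degree at most two.

Now let $\| x \|, \| y \| \leq 1$. After scaling by $1/10$, the previous step gives polynomials $p_1$ and $p_2$ of degree at most two such that, for $|t| \leq 2$,
$$
\| tx + y \|^2 = p_1(t) + O(1/n) , \qquad \| x + ty \|^2 = p_2(t) + O(1/n) .
$$
By homogeneity, the polynomials $p_1(t)$ and $t^2 p_2(1/t)$ differ by $O(1/n)$ on $[1,2]$, and hence so do their coefficients. The coefficient of $t^2$ in $p_1$ is therefore $p_2(0) + O(1/n) = \| x \|^2 + O(1/n)$. The lemma follows on computing $p_1(1) + p_1(-1)$.
\end{proof}

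To pass from an approximate parallelogram law to an ellipsoid we use Kwapie\'n's theorem, together with the reduction to polynomially many vectors from~\cite[\S 6]{FLM}.

\begin{theorem}[Kwapie\'n~\cite{Kwapien}] \label{Kwapien}
Let $g_1, g_2, \ldots$ be independent standard Gaussian variables. Suppose that a norm $\| \cdot \|_0$ on $\R^n$ satisfies
$$
T^{-2} \sum \| x_i \|_0^2 \leq \E \Big\| \sum g_i x_i \Big\|_0^2 \leq T^2 \sum \| x_i \|_0^2
$$
for all finite families of vectors. Then there is a Euclidean norm that lies between $\| \cdot \|_0$ and $T^2 \| \cdot \|_0$.
\end{theorem}

\begin{maintheorem}{V}
If $K \subset \R^n$ is hypermetric and its centroid is the origin, then $E \subset K \subset (1 + c \log n / n) E$ for some ellipsoid $E$ centered at the origin, where $c$ is an absolute constant.
\end{maintheorem}

\begin{proof}
The symmetric norm $\| x \|_0 = \max(\| x \|, \| {-x} \|)$ is within a factor $1 + 2/n$ of $\| x \|$. By John's theorem we may assume that $n$ is large. Lemma~\ref{parallelogram} and homogeneity give
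$$
\tfrac12 \big( \| x+y \|_0^2 + \| x-y \|_0^2 \big) = e^{O(1/n)} \big( \| x \|_0^2 + \| y \|_0^2 \big) .
$$
Split a sum of $M \geq 2$ vectors with independent random signs into two halves, and iterate. This yields
\begin{equation} \label{signs}
\E \Big\| \sum_{j \leq M} \pm y_j \Big\|_0^2 = e^{O(\log M / n)} \sum_{j \leq M} \| y_j \|_0^2 .
\end{equation}

Consider a finite family $(x_i)$ with $\sum \| x_i \|_0^2 = 1$. The law of $\sum g_i x_i$ depends only on $\sum x_i \otimes x_i$. By Carath\'eodory's theorem for the cone generated by the pairs $(x \otimes x, \| x \|_0^2)$, we may assume that the family has at most $n^2$ members.

By the Skorokhod embedding, each $g_i$ can be coupled, independently of the others, with a normalized sum $s_i$ of $k$ random signs so that $\| g_i - s_i \|_{L^2} = O(k^{-1/4})$. Take $k = n^8$. Since $\sum \| x_i \|_0 \leq n$, the sums $\sum g_i x_i$ and $\sum s_i x_i$ differ by $O(1/n)$ in $L^2$. Apply \eqref{signs} to the second sum, with $M \leq n^{10}$. We obtain
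$$
\E \Big\| \sum g_i x_i \Big\|_0^2 = 1 + O(\log n / n) .
$$
By Theorem~\ref{Kwapien}, the support function of $K$ is within a factor $1 + O(\log n / n)$ of a Euclidean norm, as required.
\end{proof}

\begin{corollary} \label{infinite}
Let $K$ be a nonempty convex subset of an infinite-dimensional real vector space that meets every line in a bounded open interval or not at all. Its Hilbert metric is of negative type if and only if all its finite-dimensional sections are ellipsoids.
\end{corollary}

\begin{proof}
The condition is sufficient because hyperbolic spaces are of negative type. For the converse, fix a finite-dimensional section $S$ and a point $p \in S$.

For each large $n$, choose an $n$-dimensional section of $K$ that contains $S$, and let $C$ be the cone over it. The function $\varphi$ attains its minimum on $\{ \xi \in C^* : \xi(p) = 1 \}$, and by \eqref{gradient} we have $z_\xi = p$ at the minimum. Apply Theorem~\ref{round} to the slice $C \cap \{ \xi = 1 \}$ and intersect with the span of the cone over $S$. We obtain a projective image of $S$ that lies between two homothetic ellipsoids centered at $p$, with ratio $1 + c \log n / n$.

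The polar of this image with respect to $p$ is equally close to an ellipsoid. Up to an affine map, that polar is the set of forms that are positive on the closed cone over $S$, away from its vertex, and take the value one at $p$. This set does not depend on $n$. It is therefore an ellipsoid, and so is $S$.
\end{proof}

\section{Questions and remarks}

Three problems suggested by these results remain open.

\subsection{The distance to the ball}

\begin{question}
Can the logarithm in Theorem~\ref{round} be removed?
\end{question}

No further improvement is possible. If a planar domain is within a factor $1 + \epsilon$ of an ellipse, then the squared length of its parallel chords is, away from the ends, within $O(\epsilon)$ of a quadratic polynomial. On $[-1/2,1/2]$ the function $(1+t)^{1+\sigma}(1-t)^{1-\sigma}$ is at distance of order $\sigma$ from the quadratic polynomials. The extremal domains of Theorem~\ref{power} are thus no closer to a ball than $1 + c'/n$, for some $c' > 0$.

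\subsection{Equality in the centroid inequality}

\begin{question}
For $n \geq 3$, is every domain that attains the constant in Theorem~\ref{centroid} projectively equivalent to $K_{1/(n-1)}$?
\end{question}

In the plane the extremal domains are the triangles, and the formula for $K_\sigma$ does give a triangle when $n = 2$ and $\sigma = 1$.

\subsection{Duality}

\begin{question}
Is the polar of a hypermetric domain hypermetric?
\end{question}

This holds for planar domains, for domains sufficiently close to an ellipsoid, and for the domains $K_\sigma$, whose cones are linearly equivalent to their duals. On the other hand, the corresponding statement for normed spaces is false, since $\ell_\infty^3$ does not embed isometrically in $L^1$.

\end{document}
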